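\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newcommand\ZZ{\mathbb Z}\newcommand\QQ{\mathbb Q}\newcommand\CC{\mathbb C}
\newcommand\uno{\mathbf 1}
\newcommand\cB{\mathscr B}\newcommand\cC{\mathscr C}\newcommand\cD{\mathscr D}
\newcommand\cF{\mathscr F}\newcommand\cG{\mathscr G}\newcommand\cK{\mathscr K}
\newcommand\cN{\mathscr N}\newcommand\cO{\mathscr O}\newcommand\cR{\mathscr R}
\newcommand\cX{\mathscr X}\newcommand\cY{\mathscr Y}\newcommand\cZ{\mathscr Z}
\newcommand\gh{\mathfrak h}\newcommand\ga{\mathfrak a}\newcommand\gt{\mathfrak t}
\newcommand\gm{\mathfrak m}\newcommand\so{\mathfrak{so}}
\newcommand\tO{\widetilde O}
\DeclareMathOperator\Sym{Sym}\DeclareMathOperator\Ext{Ext}
\DeclareMathOperator\End{End}\DeclareMathOperator\Aut{Aut}
\DeclareMathOperator\Spin{Spin}\DeclareMathOperator\ch{ch}
\DeclareMathOperator\td{td}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
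\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title[Zero-cycles under the action of symplectomorphisms]
{Zero-cycles on varieties of $K3^{[n]}$-type under the action of symplectomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\tau$ be a birational automorphism preserving the symplectic form of a projective hyper-K\"ahler variety $X$ of $K3^{[n]}$-type. We prove that $\tau$ is the identity on $CH_0(X)$, provided it acts trivially on the discriminant group of $H^2(X,\ZZ)$. Nothing is assumed about the order of $\tau$ or the Picard number of $X$, and $X$ need not be a moduli space of sheaves. The proviso is empty in dimension $4$. In all dimensions it holds for regular symplectomorphisms of finite order and for the square of any symplectomorphism.
\end{abstract}

\maketitle

\section{Introduction}

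This paper is concerned with the action of symplectic symmetries on $0$-cycles in dimension higher than two. Let $X$ be a complex projective hyper-K\"ahler variety with symplectic form $\sigma$. By a symplectomorphism of $X$ we mean a birational automorphism $\tau$ with $\tau^*\sigma=\sigma$. As the powers of $\sigma$ span all holomorphic forms on $X$, the Bloch--Beilinson conjectures predict that $\tau$ is the identity on $CH_0(X)$.

For $K3$-surfaces the question is settled. Guletski\u\i\ and Tikhomirov \cite{GT} treated the involution of a general invariant intersection of a quadric and a cubic in $\mathbb P^4$. Voisin \cite{Vo} treated all involutions, and Huybrechts \cite{H12} all finite orders. Infinite order is due to Li, Yu and Zhang \cite{LYZ} in Picard number at least $3$, and to Chen and Li \cite{CL} in general.

In higher dimension, Fu \cite{Fu} proved the prediction for polarized automorphisms of varieties of lines on cubic fourfolds. For $K3^{[n]}$-type it is proved in \cite{LYZ} in three situations: $X$ is a moduli space of stable objects on a $K3$-surface and has Picard number at least $4$; $\tau$ preserves a rational Lagrangian fibration (see also \cite{CLZZ}); or $\tau$ has finite order other than $2$ and $4$. Some involutions are covered there too, but those with coinvariant lattice $E_8(-2)$, the analogues of Nikulin involutions, are posed as a problem. These results pass through a surface or a cubic attached to $X$. However, a variety of Picard number $2$ or $3$ can carry a symplectomorphism of infinite order without being a moduli space of sheaves, twisted or not.

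We prove that, {\it on every projective variety of $K3^{[n]}$-type, a symplectomorphism acting trivially on the discriminant group of $H^2(X,\ZZ)$ is the identity on $CH_0(X)$} (Theorem \ref{main}). This gives the whole prediction for fourfolds of $K3^{[2]}$-type, and for regular symplectomorphisms of finite order in all dimensions (Corollary \ref{cor}). The theorems on a $K3$-surface $S$ correspond to the natural automorphisms of $S^{[2]}$. One case is left open: for $n\ge3$ a symplectomorphism can act on the discriminant group as $-1$, and then we show only that its square is the identity on $CH_0(X)$.

In the first part of the paper we study twisted derived equivalences of $X$ itself. Adapting the method of \cite{HMS} and \cite{H10}, we show that their action on cycles is determined by cohomology. The missing surface is replaced by a motive cut out by Markman's kernel on $X\times X$. Its properties come from deforming the categorical $\mathfrak{sl}_2$-action of Addington and Takahashi \cite{AT}, which we link to Markman's kernel by Arinkin's duality \cite{Ar}.

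In the second part we obtain an action of an arithmetic group of real rank $2$ on the motive of $X$. It is algebraic up to a finite error. The algebraic part is controlled by weights, and the error by the congruence subgroup property. For surfaces, the idea of factorizing a symplectomorphism in the derived category goes back to \cite{Hs}, and the use of the congruence subgroup property to \cite{LYZ}.

\section{Notation and terminology}
\label{notation}

We work over $\CC$ and fix $n\ge2$. The letters $X$, $Y$ denote manifolds of $K3^{[n]}$-type, marked within one component of the moduli space. Thus $H^2(X,\ZZ)$ is a fixed lattice $H$. We put $q(x)=(x,x)/2$ and write $s_b$ for the reflection in a vector $b$. The group $H^\vee/H$ is cyclic of order $2n-2$; let $B_0\in H^\vee$ represent its element of order $2$. Parallel transport operators preserve the orientation of positive $3$-spaces and act on $H^\vee/H$ as $\pm1$, and a birational automorphism is determined by its action on $H$. For these facts and the Torelli theorem see \cite{M11}.

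For an even lattice $\Lambda$, let $\tO(\Lambda)$ be the group of isometries trivial on $\Lambda^\vee/\Lambda$. Its subgroup $\tO^+(\Lambda)$ preserves the orientation of maximal positive subspaces. Such isometries extend, by the identity on the orthogonal complement, to every even lattice containing $\Lambda$. Let $U$ be the hyperbolic plane with isotropic basis $\alpha,\beta$ and $(\alpha,\beta)=-1$. On $(U\oplus H)_\QQ$ we have the reflection $s=s_{\alpha+\beta}$ and, for $a\in H_\QQ$, the transvection
$$
e^a(c\alpha+y+d\beta)=c\alpha+(y+ca)+(d+(a,y)+cq(a))\beta .
$$
We use freely Nikulin's criterion for splitting off a hyperbolic plane \cite{Ni} and Eichler's transitivity criterion \cite{GHS}.

A projective $X$ with N\'eron--Severi lattice $L$ is {\it very general} if its period lies outside a suitable countable union of proper real analytic subsets in the period domain $\Omega_L$ of $L^\perp$. The periods of all varieties derived from $X$ below are rational translates of that of $X$, so they can be assumed very general too.

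A class $B\in H_\QQ$ defines a gerbe banded by roots of unity. Let $D(X,B)$ be the bounded derived category of sheaves twisted by it. They have Chern characters in $CH^*(X)_\QQ$, and $c_1\equiv{\rm rk}\cdot B$ modulo $H$. We identify $K(X)_\CC$ with $CH^*(X)_\CC$ by $\ch$. By motives we mean Chow motives over $\CC$ with complex coefficients and Tate twists forgotten: a morphism $\gh(X)\to\gh(Y)$ is a class $P\in K(X\times Y)_\CC$, and it acts on cycles as the correspondence $\ch(P)\td_X$. A twisted kernel $G$ gives a morphism $[G]$, compatibly with composition. The motive $\gh(X)$ is a commutative algebra. Sums of copies of the unit $\uno$ are called {\it trivial}.

The Looijenga--Lunts--Verbitsky algebra $\so(U\oplus H)_\QQ$ acts on $H^*(X,\QQ)$, and $\log e^a$ acts as multiplication by $a$. The subalgebra generated by $H^2$ is the harmonic part of $\Sym^n(U\oplus H)_\QQ$, with $1=\alpha^n/n!$. An equivalence $D(X,B)\to D(Y,B')$ {\it realizes} an isometry $\gamma$ if its cohomological transform conjugates the Lie algebra by $\gamma$ and is $\Sym^n\gamma$ on that subalgebra. Tensoring by a line bundle of class $a$ realizes $e^a$. By \cite{Ta} and \cite[Section 8]{Be}, every untwisted equivalence realizes, after a shift, an isometry of the lattice $e^{B_0}(U\oplus H)$.

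Suppose $G$ realizes $\gamma$, and deform $X$ and $Y$ so that their periods stay related by $\gamma$. The Hodge grading operator is a multiple of $\sigma\wedge\bar\sigma\in\so(H_\CC)$, so $\ch(G)$ stays a Hodge class. The kernel $G$ is semiregular. Indeed, this property is invariant under equivalences, and for the diagonal, near which the gerbe is trivial, it says that $HH^2(X)$ acts faithfully on $HH_*(X)$. Therefore $G$ deforms, formally by \cite{Pr}, and over an \'etale neighbourhood in a projective family by \cite{Pe}.

\section{Rigidity of derived equivalences}

For a projective $X$ fix a very general deformation $\cX$ over a disc, which we shrink when necessary.

\begin{proposition}
\label{rigid}
Let $G:D(X,B)\to D(Y,B')$ realize $1\oplus g$, where $g\in O(H)$. Let $\cY$ be the deformation of $Y$ whose periods are the $g$-images of those of $\cX$. Then the fibred product of $\cX$ and $\cY$ contains an irreducible subvariety $\cZ$ whose very general fibre is the graph of an isomorphism $\phi_t$ inducing $g$, and
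$$
[G]=[\cO_{\cZ_0}],\qquad \ch(G)\td_X=[\cZ_0].
$$
In particular, $z_g=[G]$ does not depend on $G$, $B$, $B'$, and it is the identity if $X=Y$ and $g=1$.
\end{proposition}

\begin{proof}
The subvariety $\cZ$ is unique, because $\phi_t$ is determined by $g$. This gives the last assertion.

Locally $G$ is a complex of free modules of total rank at most some $N$. Assume first that the orders of $B$ and $B'$ modulo $H$ exceed $N$. Let $\mathfrak X$, $\mathfrak Y$ be the completions of the two families along the central fibres, and $\mathfrak X_\eta$, $\mathfrak Y_\eta$ their rigid analytic generic fibres. The kernel extends to a twisted perfect complex $\cG$ on $\mathfrak X\times\mathfrak Y$.

Let $R=\CC[[t^{1/e}]]$, and let $P$ be a twisted coherent sheaf on $\mathfrak Y_R$, flat over $R$. The Chern character of its reduction $P_0$ stays Hodge along the disc, hence on all deformations of $Y$. So $c_1(P_0)=0$, and the rank of $P$ is divisible by the order of the twist. If the rank is zero, the support cycle of $P_0$ is absolutely trianalytic, hence zero-dimensional by \cite{V98}, \cite{SV}. The vanishing of $c_1$ and of $H^1(\cO)$ also shows that all line bundles on $\mathfrak Y_\eta$ are trivial.

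Apply this to the cohomology sheaves, modulo $t$-torsion, of the restriction $\cG_x$ to an $R$-point $x$ of $\mathfrak X$. Their ranks are at most $N$, so $\cG_x$ has finite support on the generic fibre. Since $G$ is an equivalence, $\cG_x$ has the same self-extensions as $\cO_x$. Hence it is generically a shifted skyscraper sheaf of length one, \cite[Lemma 4.5]{HFM}. The same holds for the transposed kernel. As in \cite[Corollary 5.23]{HFM}, it follows that $\cG_\eta$ is, up to shift, a twisted line bundle $\mathscr L$ on the graph of an isomorphism. Let $\mathfrak Z$ be the closure of this graph in $\mathfrak X\times\mathfrak Y$.

Choose $k>1$ congruent to $1$ modulo the order of the gerbe, so that $\mathscr L^k\simeq\mathscr L$. The cohomology sheaves of the $k$-th derived tensor power of $\mathscr L$ on the product are $\mathscr L\otimes\wedge^i(\Omega\otimes W)$, where $W$ is the standard representation of $\mathfrak S_k$. Take the trace of a $k$-cycle and reduce to the central fibre. For the Adams operation $\psi^k$ we obtain
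$$
\psi^k(\ch(G)\td_X)=k^{2n}\ch(G)\td_X .
$$
So this class has pure codimension $2n$ and equals $\pm[\mathfrak Z_0]$. Its action on cohomology shows that the sign is $+$, and that $\mathfrak Z_0$ has degree one over both factors.

By Artin approximation in the relative Douady space, $\mathfrak Z_0$ is the central fibre of a convergent flat family. Very general $\cX_t$ and $\cY_t$ have no proper subvarieties of positive dimension, loc.~cit. Thus the cycle of a very general member, which has bidegree $(1,1)$ and acts as $g$, is the graph of an isomorphism. Let $\cZ$ be the component swept out by these graphs. The computation with $\psi^k$ applies to $\cO_\cZ$ too, and gives both formulas.

In general, take a primitive $a\in NS(X)$ and a large prime $p$, and tensor $G$ with the twisted line bundle of class $u/p$, where $u=p_2^*g(a)-p_1^*a$. The result still realizes $1\oplus g$, and the first case applies. Hence $\exp(u/p)\ch(G)\td_X=[\cZ_0]$ for all large $p$. The left side is a polynomial in $1/p$, so the equality holds at $1/p=0$.
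\end{proof}

Let $P$ and $Q$ be untwisted perfect complexes on the $k$-th fibred powers of $\cX$ and $\cY$, which correspond under $\phi_t$ for very general $t$. By base change, the isomorphism on one such fibre extends to a morphism from the transform of $P$ by $\cO_\cZ^{\boxtimes k}$ to $Q$. Its cone is torsion over the disc, whence
\begin{equation}
\label{transport}
z_g^{\otimes k}[P_0]=[Q_0].
\end{equation}
Taking structure sheaves of diagonals, we see that $z_g$ is an isomorphism of algebras whose inverse is its transpose. By the proposition it preserves codimension, and so commutes with Adams operations.

The next argument is that of \cite{H03}.

\begin{lemma}
\label{limit}
Let $Z$ be an effective $2n$-cycle on $X\times X$, of degree one over both factors and non-zero on $H^{2n,0}$. If $Z$ acts on $H$ as a birational automorphism $\tau$, then it acts as $\tau$ on $CH_0(X)$.
\end{lemma}

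\begin{proof}
Some component of $Z$ dominates both factors. It is the graph of a birational map $\tau'$, and the other components dominate neither factor. For an ample $h$ we get $\tau_*h=\tau'_*h+D$ with $D$ effective. Comparing squares, $(D,\tau_*h+\tau'_*h)=0$, which forces $D=0$. So $\tau_*=\tau'_*$ on $NS(X)$. The other components also annihilate the transcendental lattice. Hence $\tau'=\tau$.
\end{proof}

\begin{proposition}
\label{realize}
Let $X$ be very general of Picard number at most $12$. Let $\gamma$ be a rational isometry with $e^{-B'}\gamma e^B\in\tO^+(U\oplus H)$, which takes the period of $X$ to the period of $Y$. Then $\gamma$ is realized by an equivalence $D(X,B_0+B)\to D(Y,B_0+B')$.
\end{proposition}

\begin{proof}
Choose polarizations of $X$ and $Y$. By the Torelli theorem, they are fibres of two projective families over a variety \'etale over an arithmetic quotient of $\Omega_L$, with periods related by $\gamma$. By Section \ref{notation}, if $\gamma$ is realized at one point then it is realized on a Zariski open set. There are only countably many choices of all the data, so it is enough to find one such point.

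Let $T=L^\perp_\QQ$. The lattice $T'=T\cap e^B(U\oplus H)$ lies in both $T\cap H^\vee$ and $T\cap\gamma^{-1}H^\vee$, and each quotient is generated by two elements. As $\dim T\ge11$, for every prime $p$ some plane in $T'/p$ injects into the reductions of both lattices. By weak approximation, the rational positive planes in $T$ which meet the three lattices in the same subgroup are dense in $\Omega_L$.

The fibres $X_1$, $Y_1$ at such a point have Picard number $21$ and isomorphic transcendental lattices. The Brauer classes of $B$, of $B'$ and of all elements of $H^\vee$ vanish on them. Using twisted line bundles, we may suppose that $B=B'=0$ and regard $D(-,B_0)$ as untwisted. By Eichler's criterion and \cite{A16}, both fibres are birational to the same $S^{[n]}$, where $S$ has Picard number $20$. They are derived equivalent to it by \cite{MSYZ}.

Since $U\subset NS(S)$, every Hodge isometry of $U\oplus H$ which preserves the orientation and is $\pm1$ on the discriminant group is realized on $S^{[n]}$, \cite[Theorem 9.8]{Be}. By Eichler's criterion we can thus adjust the two equivalences to realize isometries of the form $1\oplus g$. By Proposition \ref{rigid} these $g$ are parallel transport operators. Hence $\gamma$, transported to $S^{[n]}$, is covered by the theorem just quoted.
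\end{proof}

\section{Markman's kernel}

Let $S$ be a $K3$-surface with ${\rm Pic}(S)=\ZZ h$ and $h^2=2n-2$. Let $X_0=M(0,h,1-n)$ be the compactified Jacobian of $|h|$, with twisted universal sheaf $\mathscr U$. The kernel $\mathscr U^{\boxtimes m}$ on $S^m\times X_0$ defines a functor $\Phi_m$ from the $\mathfrak S_m$-equivariant derived category of $S^m$. We write $*$ for right adjoints. All left adjoints below differ from them by even shifts. Put
$$
\cF=\Phi_1\Phi_1^*,\qquad \cC_m=\Phi_m\Phi_m^*=\Sym^m\cF ,
$$
the symmetric power being taken for the tensor product on $X_0\times X_0$. The fibre of $\cF$ at $(x,y)$ is $R{\rm Hom}(\mathscr U_x,\mathscr U_y)[2]$. Normalize $\mathscr U$ so that $c_1(\cF)=0$. Then it is twisted by a generator $\theta$ of $H^\vee/H$, and the $H^2\otimes H^2$-component of $\ch_2(\cF)$ is, up to sign, the inverse of the form on $H$, \cite{M20}.

We need the following result of Markman, Mehrotra and Verbitsky, \cite{M20}, \cite{MM}, \cite{MMV}.

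\medskip
\begin{itemize}
\item[(M)] {\it The complex $\cF$ extends to a twisted perfect complex on the fibred square of the Kuranishi family of $X_0$, over a base $\cB$. An isomorphism between two very general fibres which preserves $\theta$ identifies the corresponding complexes.}
\end{itemize}
\medskip

For a projective fibre $X$, let $\kappa$ be the class of $\cF$ on $X\times X$, and let $\kappa_m=\Sym^m\kappa$.

\begin{theorem}
\label{kernel}
After shrinking $\cB$, the following holds for every projective fibre $X$.
\begin{itemize}
\item[(i)] $\kappa/n$ is a projector, and $\kappa_n$ is an automorphism of $\gh(X)$.
\item[(ii)] If $\ga$ is the image of $\kappa$, the multiplication $\Sym^n\ga\to\gh(X)$ is a split monomorphism.
\item[(iii)] The reflection $s$ is realized by an autoequivalence $\cR$ of $D(X,B_0)$, such that $[\cR]-1$ is a polynomial without constant term in the endomorphism $\kappa_{n-1}$.
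\end{itemize}
\end{theorem}

\begin{proof}
{\it Step 1: the $\mathfrak{sl}_2$-action.} Fix $1\le m\le n$. Give the moduli space $M(r,h,r+n-1-m)$ the weight $\chi=2r+n-1-m$. By \cite{AT} and \cite{CKL}, these spaces carry a strong categorical $\mathfrak{sl}_2$-action. The kernels $E^{(k)}$, $F^{(k)}$ are line bundles on correspondences, and the right adjoint of $E^{(k)}$ on weight $\chi$ is $F^{(k)}[k(\chi+k)]$. They satisfy the relations of quantum $\mathfrak{sl}_2$ in the split Grothendieck ring of kernels. By Krull--Schmidt this ring is free over $\ZZ[z^{\pm1}]$, where $z$ is the shift, and an identity in it amounts to an isomorphism of direct sums. We write $\{j\}$ for quantum integers.

For $r=0$ the space is a compactified Picard scheme of $|h|$, and for $r=1$ it is $S^{[m]}$. The correspondence between them is the relative Hilbert scheme $C^{[m]}$ of curves in $|h|$, with its Abel map. Arinkin \cite[Section 4]{Ar} shows that the pull-back of the Poincar\'e sheaf by the Abel map is the image of $\mathscr U^{\boxtimes m}$ under the Bridgeland--King--Reid--Haiman equivalence, up to the sign character and line bundles on $C^{[m]}$ and $X_0$. The twisted Poincar\'e sheaf gives an equivalence over $|h|$, \cite[Section 3]{ADM}. The group ${\rm Pic}(C^{[m]})$ is generated by pull-backs from $S^{[m]}$ and $|h|$: the map $C^{[m]}\to S^{[m]}$ is a projective bundle off codimension two if $m<n$, and is birational with one exceptional divisor if $m=n$.

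Consequently, up to equivalences of source and target, $\Phi_m$ is the functor $F$ from weight $n+1-m$ to weight $n-1-m$. Up to an even shift, $\cC_m$ becomes $E^*E$.

We claim that
\begin{equation}
\label{parity}
\Ext^{\rm odd}(\cC_m^j,\cC_m^k)=0
\end{equation}
for all powers under composition. By adjunction we may take $j=0$, and $\Ext^\bullet(1,(E^*E)^k)$ is an even shift of $\Ext^\bullet(1,(EE^*)^k)$ on the next weight. That weight is positive, so there $EE^*$ is a sum of even shifts of $1$ and $E^*E$. The moduli spaces have no odd Hochschild cohomology, and descending induction on the weight proves the claim.

A morphism $P\to Q$ between restrictions of complexes defined over $\cB$ extends near the central fibre if $\Ext^1(P,Q)=0$. Isomorphisms then extend to isomorphisms. An idempotent which extends can be extended to an idempotent, the local ring of $\cB$ being Henselian.

\smallskip
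{\it Step 2: proof of {\rm (i)} and {\rm (ii)}.} For $m=1$ the top weight is $n$, so $\Phi_1^*\Phi_1$ is a sum of $n$ even shifts of the identity. For $m=n$ the weights involved are $\pm1$. By the representation theory of $\mathfrak{sl}_2$, both $\cC=\cC_n$ and $\cD=\Phi_n^*\Phi_n$ are annihilated by
$$
P(x)=\prod_{j=1}^N(x-\{j\}^2),\qquad N\gg0 .
$$
By (\ref{parity}), the resulting isomorphisms for $\cF\cF$ and $P(\cC)$ extend over $\cB$. At $z=1$ the constant term of $P$ is non-zero, and (i) follows.

The kernel $\cD$ does not live on $X_0$, so we transport it there. Let $J={\rm Ind}\circ(\Phi_1^*)^{\boxtimes n}$, and put
$$
\cK=\Phi_nJ=\bigotimes_{j=1}^n\cF(x_j,y),\qquad \cN=J^*J .
$$
Up to an even shift, $\cN$ is the sum of $w\circ\cF^{\boxtimes n}$ over $w\in\mathfrak S_n$. Thus $\cK$, $\cN$ and $J^*\cD^kJ=\cK^*\cC^{k-1}\cK$, for $k\ge1$, all extend over $\cB$.

The counit $JJ^*\to1$ gives a morphism $\cK\cK^*\to\cC$. It is the $n$-th tensor power of a morphism $\cF\cF^*\to\cF$, followed by symmetrization, so it extends. Now let $\varphi:\cD^k\to\cD^l$ be a morphism of even degree, with $k,l\ge1$. Under the adjunction for $\cK$, which holds over $\cB$, the morphism $J^*\varphi J$ corresponds to the composition
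$$
\cK\cK^*\cC^{k-1}\cK\cK^*\longrightarrow\cC^{k+1}\longrightarrow\cC^{l-1},
$$
where the second arrow is adjoint to $\varphi$. By (\ref{parity}), $J^*\varphi J$ extends.

The identity is a summand of $\cD$. Applying the above to the projector, we get a summand of $\cK^*\cK$ over $\cB$ which deforms $\cN$. On the central fibre $\Ext^1(\cN,\cN)=0$, since by adjunction it is a sum of odd extension groups between graphs of permutations of $S^n$. So that summand is $\cN$, and $J^*\varphi J$ extends also when $k$ or $l$ is zero.

Hence the isomorphism expressing $J^*P(\cD)J=0$ extends. On a projective fibre it shows that $[\cN]$ is a left multiple of $[\cK]$. But $[\cN]$ is a non-zero multiple of the projector onto $\Sym^n\ga$, and $[\cK]$ is $\kappa^{\otimes n}$ followed by multiplication. This proves (ii).

\smallskip
{\it Step 3: construction of $\cR$.} Take $m=n-1$. On weight $0$ put $b_k=F^{(k)}E^{(k)}$ and $\Theta_k=b_k[-k]$, so that $\Theta_1=\cC_{n-1}$. By \cite{CKL}, \cite{AT}, the convolution $\cR$ of the Rickard complex $\cdots\to\Theta_1\to\Theta_0=1$ is an equivalence. For $j\le k$ the $\mathfrak{sl}_2$-relations give, with quantum binomial coefficients,
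\begin{equation}
\label{product}
b_kb_j=\sum_{i=0}^j\binom{k+j}{i}\binom rk\binom rj\,b_r,\qquad r=k+j-i .
\end{equation}
In particular $b_kb_1=\{k+1\}^2b_{k+1}+\{k\}\{k+1\}b_k$. So $\Theta_k$ is a summand of an even shift of $\Theta_1^k$. By (\ref{parity}), the $\Theta_k$ and this recursion extend over $\cB$. For $k\ge1$ the class $[\Theta_k]$ is therefore a polynomial in $\kappa_{n-1}$ without constant term.

The convolution is a sequence of cones. The obstructions to extending the morphisms involved lie in groups filtered by subquotients of $\Ext^2(b_k,b_j)$, $j<k$. For $j=k-1$ this is $\Ext^1(\Theta_k,\Theta_{k-1})=0$. In general $b_k$ is self-adjoint, and $\Ext^\bullet(1,b_r)=\Ext^{\bullet-r^2}(E^{(r)},E^{(r)})$ starts in degree $r^2$. By (\ref{product}), $\Ext^\bullet(b_k,b_j)$ lives in degrees not less than the minimum of
$$
r^2-ir-k(r-k)-j(r-j)=k^2+j^2-2ir\ \ge\ (k-j)^2 .
$$
So all obstructions vanish. Thus $\cR$ extends, it is an equivalence on nearby fibres, and its class $\sum(-1)^k[\Theta_k]$ has the required form.

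\smallskip
{\it Step 4: the action of $\cR$ on cohomology.} This action is constant over $\cB$ and commutes with all Hodge gradings, hence with $\so(H)$. There are projective fibres on which the twist is trivial. By the results of \cite{Ta}, \cite{Be} quoted in Section \ref{notation}, a shift of $\cR$ realizes $w\oplus1$ with $w\in O(U)$.

On $X_0$ the operator $\cR-1$ factors through $S^{[n-1]}$. So $\cR$ fixes $\sigma^n$, and no shift is needed. Let $\omega$ span $H^{2n-2,0}(S^{[n-1]})$. The space of weight $4$ has dimension less than $2n-2$. Hence $\Phi_{n-1}^*\Phi_{n-1}\omega=2\omega$, and on $\bigoplus_{p-q=2n-2}H^{p,q}(X_0)$ the operator $\cR=1-\Phi_{n-1}\Phi_{n-1}^*$ is the reflection in $\Phi_{n-1}\omega$.

Thus $w$ is the reflection in $\alpha\pm\beta$, and $\Phi_{n-1}\omega$ is proportional to $\sigma^{n-1}\pm c\,\sigma^n\bar\sigma$ with $c>0$. The Mukai pairing of this class with its conjugate has the sign $\pm(-1)^{n-1}$. By adjunction it has the sign of the pairing of $\omega$ with $\bar\omega$, which is $(-1)^{n-1}$. So $w\oplus1=s$.
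\end{proof}

If the period plane of $X$ contains no non-zero rational vector, its monodromy orbit is dense in the period domain, \cite{V17}. Therefore a very general $X$ of Picard number at most $12$ is birational to a fibre over $\cB$. We always choose such a birational model.

\section{The $\Gamma$-action on $\gh(X)$}
\label{gamma}

In this section $X$ is very general, $L=NS(X)$ has rank $\rho\le12$, and either $\rho\ge3$, or $\rho=2$ and $L$ is anisotropic. Put
$$
\gh=\gh(X),\qquad V=(U\oplus L)_\CC,\qquad \Gamma=\tO^+(U\oplus L).
$$
By Propositions \ref{rigid} and \ref{realize}, the classes of autoequivalences of $D(X,B_0)$ define a homomorphism $\pi:\Gamma\to\Aut(\gh)$. We have $\pi(s)=[\cR]$, and $\pi(g)=z_g$ for $g\in\tO^+(L)$.

Such a $g$ preserves $\theta$. By (M) and (\ref{transport}), $z_g\otimes z_g$ fixes the class of the untwisted complex $\cF^{\otimes(2n-2)}$. As $\kappa$ has non-zero rank, $z_g\otimes z_g$ fixes $\kappa$. In other words, $z_g$ commutes with $\kappa$.

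\begin{proposition}
\label{lie}
There is an algebraic representation $\pi^{\rm alg}$ of $\Spin(V)$ in a finite-dimensional subalgebra of $\End(\gh)$ with the following properties. On a subgroup of finite index in $\Gamma$ one has $\pi(\gamma)=\pi^{\rm alg}(\tilde\gamma)$ for some lift $\tilde\gamma$. For every $\gamma\in\Gamma$, the operator $\pi(\gamma)$ conjugates $\so(V)$ by $\gamma$.
\end{proposition}

\begin{proof}
For $a\in L$ let $e_a=\log\pi(e^a)$, the multiplication by $a$, and let $f_a=\pi(s)e_a\pi(s)$. Suppose $a,b$ span an indefinite anisotropic plane $K$. Then $\Spin(U_\QQ\oplus K)$ is $SL_2$ over a real quadratic field, and the transvections and their conjugates by $s$ are elementary matrices. They boundedly generate an arithmetic subgroup, \cite[Section 6]{Mo}. Since $\pi$ is polynomial on the two elementary subgroups, the image of that subgroup spans a finite-dimensional algebra. By superrigidity \cite{Se}, $\pi$ is algebraic on a smaller arithmetic subgroup. Hence $[[e_a,f_b],e_a]$ is given by the same formula as in $\so(V)$.

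Such pairs $(a,b)$ are Zariski dense, so the formula holds for all pairs. By polarization $[[e_a,f_b],e_c]\in e_L$, and likewise with $e$ and $f$ exchanged. So the complex span of $e_L$, $[e_L,f_L]$ and $f_L$ is a perfect finite-dimensional Lie algebra. Passing to cohomology maps it onto $\so(V)$, injectively on $e_L+f_L$. The kernel lies in $[e_L,f_L]$ and is central, hence zero.

This Lie algebra has a basis of nilpotent endomorphisms. It thus generates a finite-dimensional associative algebra and integrates to $\pi^{\rm alg}$. The two representations agree on the group generated by the $e^a$ and $se^as$, which has finite index in $\Gamma$ by the theorem of Vaserstein, Raghunathan and Venkataramana, see \cite{Ve}. The last assertion follows by taking logarithms of suitable powers of the $\gamma$-conjugates of these generators.
\end{proof}

By Zariski density, $\Spin(L_\CC)$ acts on $\gh$ by algebra automorphisms, which commute with $\kappa$ and with Adams operations. Choose isotropic $\ell,\ell'\in L_\CC$ with $(\ell,\ell')=1$, and let $V'$ be their orthogonal complement in $V$. Let $\delta\in\so(L_\CC)$ act by $1$, $-1$, $0$ on $\ell$, $\ell'$, $V'$ respectively. It gives weight decompositions $\gh=\bigoplus\gh_k$ and $\ga=\bigoplus\ga_k$, with $k\in\frac12\ZZ$. Let $\gt$ be the $\Spin(L_\CC)$-invariant part of $\ga$, let $V_{(k)}$ be the harmonic part of $\Sym^kV$, and put
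$$
\xi=\kappa(\ell^n\ell'^{\,n-1})\in K(X)_\CC .
$$

\begin{proposition}
\label{weights}
\begin{itemize}
\item[(i)] The motive $\ga$ is the sum of $\gt$ and a trivial motive, and $\xi^{n-1}:\gt\to\gh_{n-1}$ is a split monomorphism.
\item[(ii)] Let $V_{(n-1)}\otimes\gm$ be the $V_{(n-1)}$-isotypic part of $\gh$. Then
$$
\gh_{n-1}=(\ell^{n-1}V'\otimes\uno)\oplus(\ell^{n-1}\otimes\gm).
$$
\item[(iii)] The group $\Gamma$ acts on $V_{(n-1)}\otimes\gm$ by $\gamma\otimes\varepsilon(\gamma)$, where $\varepsilon:\Gamma\to\Aut(\gm)$ is a homomorphism with finite image, and $\varepsilon(s)=\varepsilon(e^a)=1$.
\end{itemize}
\end{proposition}

\begin{proof}
For an ample $a$, the element $2\delta$ is conjugate in $\so(V)$ to the neutral element of an $\mathfrak{sl}_2$-triple containing $e_a$. So for $k\ge0$ the identity of $\gh_k$ factors through $e_a^{2k}$. This operator vanishes for $k>n$, factors through finitely many points for $k=n$, and factors through a curve for $k=n-\frac12$. A summand of the motive of a curve without cohomology is zero. As $H^{4n}(X,\CC)=\CC$ and $H^{4n-1}(X,\CC)=0$, we get $\gh_n=\uno$, and $\gh_k=0$ for all other $k>n-1$.

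The class $\xi$ has weight $1$. By the description of $\ch_2(\cF)$, it pairs non-trivially with $\ell^{n-1}\ell'^{\,n}$, so it splits off a copy of $\uno$ from $\ga_1$. By Theorem \ref{kernel}(ii), multiplication by $\xi^{n-1}$ makes $\ga_k$ a summand of $\gh_{k+n-1}$. Exchanging $\ell$ and $\ell'$, we conclude that $\ga=\ga_{-1}\oplus\ga_0\oplus\ga_1$ with $\ga_{\pm1}\simeq\uno$. Every non-trivial irreducible representation of $\Spin(L_\CC)$ has a non-zero $\delta$-weight, and (i) follows.

The weights on the second factor grade the ring $K(X\times X)_\CC$, compatibly with Adams operations. The class $\kappa$ has weights at most $1$. Its component $\kappa^+$ of weight $1$ factors through $\uno$, so it is an exterior product. Expressing $\Sym^{n-1}$ in Adams operations, we find that the component of $\kappa_{n-1}$ of weight $n-1$ is $(\kappa^+)^{n-1}/(n-1)!$, again an exterior product. By Theorem \ref{kernel}(iii), the projector $(1-\pi(s))/2$ of $\gh_{n-1}$ factors through $\uno$.

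The representation $V_{(n)}$ occurs in cohomology, and $\gh_n=\uno$. Hence $\gh=(V_{(n)}\otimes\uno)\oplus\gh'$, where $\gh'$ has weights at most $n-1$. The first summand contributes $\ell^{n-1}V'$ to $\gh_{n-1}$, and our projector is already non-zero there, on $\ell^{n-1}(\alpha+\beta)$. Therefore $\pi(s)=1$ on $\gh'_{n-1}$.

It follows that the elements of $\so(V')$ which are odd under $s$ annihilate $\gh'_{n-1}$. They generate $\so(V')$. So every irreducible constituent of $\gh'$ which reaches the weight $n-1$ is $V_{(n-1)}$. This is (ii), and (iii) follows from Schur's lemma and Proposition \ref{lie}.
\end{proof}

To compute $\varepsilon$ we need a local statement. The subscript $p$ on a lattice denotes the $p$-adic completion. Let $E_p$ be the group generated by the $e^a$ and $se^as$, for $a\in L_p$. It is normalized by $O(U_p)$.

\begin{lemma}
\label{local}
$\tO(U_p\oplus L_p)=E_p\cdot O(U_p)$.
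\end{lemma}

\begin{proof}
Choose a basis $x_1,\dots,x_\rho$ of $L_p$, and let $L^j$ be the span of the first $j$ vectors. Suppose $\gamma-1$ maps the dual lattice into $U_p\oplus L^j$. This holds for $j=\rho$, and for $j=0$ it means $\gamma\in O(U_p)$. We lower $j$ by multiplying $\gamma$ with $s$ and with $e^a$, $a\in L^j$.

Let $x^*$ be the $j$-th vector of the dual basis, and write $\gamma x^*=c\alpha+(x^*+l)+d\beta$, with $l\in L^j$. As $(\gamma x^*,\gamma x_j)=1$, one of $c$, $d$, $(x^*+l,a)$ is a unit for some $a\in L^j$. So we can make $c$ a unit. Applying $e^{-l/c}$ we get $c\alpha+x^*$, the coefficient of $\beta$ being zero because $q$ is preserved. Applying $s$ and $e^{cx_j}$ we get $x^*$. Now the image of $\gamma-1$ is orthogonal to $x^*$, and so lies in $U_p\oplus L^{j-1}$.
\end{proof}

\begin{proposition}
\label{epsilon}
Let $g\in\tO^+(L)$, and assume $\det g=1$ if $\rho=2$. Then $\varepsilon(g)=1$.
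\end{proposition}

\begin{proof}
First, let $\alpha',\beta'\in U\oplus L$ be any isotropic vectors with $(\alpha',\beta')=-1$. By Eichler's criterion, an element of $\tO^+(U\oplus H)$ takes them to $\alpha,\beta$. By Proposition \ref{realize} it is realized by an equivalence $D(X,B_0)\to D(Y,B_0)$, for some $Y$. This equivalence intertwines the representations $\pi$, hence also $\pi^{\rm alg}$ and $\varepsilon$. Proposition \ref{weights} for $Y$ gives
\begin{equation}
\label{cusp}
\varepsilon(s_{\alpha'+\beta'})=1 .
\end{equation}

By Lemma \ref{local}, the spinor norm of an element of $\Gamma$ of determinant $1$ is a unit at every prime. It is also positive, so the element lifts to the rational spin group. That group has strong approximation and the congruence subgroup property, \cite{Se}, \cite{Kn}, \cite{Ra}. So $\varepsilon$ extends continuously to the product of the preimages of the groups $\tO(U_p\oplus L_p)$ in the local spin groups. It is trivial on the unipotent lifts of the generators of $E_p$. By Lemma \ref{local}, it is determined by its restriction $\chi$ to $\prod\Spin(U_p)=\prod\ZZ_p^\times$. Fix a sufficiently divisible level $N$, and view $\chi$ as a homomorphism on $(\ZZ/N)^\times$. Since $\varepsilon(s)=1$, the triviality of $\chi$ implies that of $\varepsilon$.

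Let $c\nmid N$ be a prime modulo which $L$ is isotropic. Choose $l\in NL$ with $q(l)=cd$ and $c\nmid d$. Choose $y=i\alpha+j\beta$ with $cj+di=1$ and $N\mid i$. Then
$$
\alpha'=c\alpha+l+d\beta,\qquad \beta'=y+q(y)\alpha'
$$
form a pair as above, congruent to $c\alpha$, $c^{-1}\beta$ modulo $N$. Hence a lift of $s_{\alpha'+\beta'}s$ is congruent to $c\in\Spin(U)$, and (\ref{cusp}) gives $\chi(c)=1$. If $\rho\ge3$, almost all primes $c$ qualify, and $\chi=1$ by Dirichlet's theorem.

Let $\rho=2$, and let $\Bbbk$ be the real quadratic field splitting $L$. We have shown that $\chi$ factors through the quadratic character of $\Bbbk$. Let $p$ be a prime ramified in $\Bbbk$. If $q$ takes a value prime to $p$ on $L$, the lifts of the generators of $E_p$ generate a group containing $SL_2(\ZZ_p)\supset\Spin(U_p)$. Then $\chi$ is trivial on $\ZZ_p^\times$, where the quadratic character is not, so $\chi=1$.

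Otherwise $q|_L$ is a primitive form of discriminant divisible by $p$, times a multiple of $p$. Hence there is a primitive $l\in L$ with $p^2\mid q(l)$ and $(l,L)\subset p\ZZ$. In this case we use induction on the discriminant of $L$, by means of the following move.

Let $b\in H$ satisfy $q(b)=m>0$ and $(b,L)\subset m\ZZ$. The isometry $\gamma=e^{b/m}se^bse^{b/m}$ preserves $U_\QQ$ and is $s_b$ on $H_\QQ$. Let $Y$ have the period $s_b\sigma$. Then $s_bL\subset NS(Y)$, and $g'=s_bgs_b$ lies in $\tO^+(NS(Y))$. Put $B=-b/m$, so that $gB-B\in L$. By Proposition \ref{realize}, $g$ is realized on $D(X,B_0+B)$, and $\gamma$ is realized by an equivalence of this category with $D(Y,B_0-B)$. By Proposition \ref{rigid}, $z_g$ and $z_{g'}$ are conjugate.

We may suppose $g\ell=\lambda\ell$ with $\lambda>1$. Then $\gh_{n-1}$ is the eigenspace of $z_g^k$ for the eigenvalue $\lambda^{k(n-1)}$, if $k$ is sufficiently divisible. By Proposition \ref{weights}, $\varepsilon(g)=1$ if and only if $z_g=\lambda^{n-1}$ on this eigenspace. So the assertions for $(X,g)$ and $(Y,g')$ are equivalent.

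It remains to make the image of $L$ non-primitive by such moves. Choose two orthogonal hyperbolic planes in $L^\perp$, the first with isotropic basis $u,u'$ and $(u,u')=1$. Choose $x\in L^\vee$ with $(x,l)=1$, and $m>0$ with $mx\in L$. The move with $b=mx+u+(m-q(mx))u'$ replaces $l$ by $l-b$, which pairs to $1$ with $-u'$. Denote this new vector by $l$ again. Adding to $-u'$ a vector of the second plane, we find $y$ with $(l,y)=1$ and $q(y)=-q(l)/p^2$. If the lattice is still primitive, make the move with $b=l+py$. Here $q(b)=p$, and
$$
s_bl=l-(1+2q(l)/p)(l+py)\in pH .
$$
Thus the discriminant of the N\'eron--Severi lattice drops.
\end{proof}

\section{The $\tau$-action on $CH_0(X)$}

\begin{theorem}
\label{main}
Let $X$ be a complex projective hyper-K\"ahler variety of $K3^{[n]}$-type, $n\ge2$. Let $\tau$ be a birational automorphism of $X$ which preserves the symplectic form and acts trivially on the discriminant group of $H^2(X,\ZZ)$. Then $\tau_*:CH_0(X)\to CH_0(X)$ is the identity.
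\end{theorem}

\begin{proof}
Let $L=NS(X)$ have rank $\rho$, and let $g$ be the action of $\tau$ on $H$. It is trivial on $L^\perp$ and on $H^\vee/H$. As $H^\vee\to L^\vee$ is surjective, $g\in\tO^+(L)$.

If $\rho\ge13$, the algebraic part of the Markman--Mukai lattice contains a hyperbolic plane. Then $X$ is a moduli space of stable objects on a $K3$-surface, \cite{A16}, \cite{BM}, and the theorem is the result of \cite{LYZ} recalled in the introduction. If $\rho=1$, then $g=1$. If $\rho=2$ and $\det g=-1$, then $g$ extends to a reflection of the unimodular Mukai lattice, so it is the reflection in a $(-2)$-class. This is impossible, since the movable cone lies on one side of every such class, \cite[Section 9]{M11}. If $\rho=2$, $\det g=1$ and $L$ is isotropic, then again $g=1$. So we may assume that $L$ and $g$ are as in Section \ref{gamma} and Proposition \ref{epsilon}.

Suppose first that $X$ is very general. The assertion is birationally invariant, so we take $X$ to be a fibre over $\cB$. By Witt's theorem, some $\tilde g\in\Spin(L_\CC)$ acts on $\ell$ and $\ell'$ as $g$ does. Put
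$$
\nu=\pi^{\rm alg}(\tilde g)^{-1}z_g .
$$
This is an automorphism of the algebra $\gh$ which commutes with $\kappa$ and fixes $\xi$. On $\gt$ it coincides with $z_g$, and has finite order there by Proposition \ref{lie}. On $\ell^{n-1}\otimes\gm$ it is the identity, by Proposition \ref{epsilon}. So the split monomorphism $\xi^{n-1}$ sends the summand $(z_g-1)\gt$ into the trivial motive $\ell^{n-1}V'\otimes\uno$. By Proposition \ref{weights}(i), $\ga$ is therefore the sum of a motive fixed by $z_g$ and a $z_g$-stable trivial motive.

Let $x$ be a general point of $X$, and let $y=\tau(x)$. By Proposition \ref{rigid} and Lemma \ref{limit}, $z_g[x]=[y]$. Hence
$$
\kappa[y]-\kappa[x]=(z_g-1)\kappa[x]
$$
is a homologically trivial cycle on a trivial motive, and so it vanishes. Restriction to $\{x\}\times X$ commutes with symmetric powers, whence
$$
\kappa_n[y]=\Sym^n(\kappa[y])=\Sym^n(\kappa[x])=\kappa_n[x].
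$$
By Theorem \ref{kernel}(i), $[y]=[x]$ in $CH_0(X)_\CC$. (For moduli spaces of sheaves, compare this step with \cite{MZ}.) The group $CH_0(X)$ is generated by general points and is torsion free by Roitman's theorem. So $\tau_*$ is the identity.

Now put an arbitrary $X$ into a complete algebraic family of $L$-polarized varieties. A very general member $X_t$ has the same N\'eron--Severi lattice and the same movable cone as $X$, so $g$ is induced by a birational automorphism $\tau_t$ of $X_t$, \cite{M11}. After a proper surjective base change, the graphs of the $\tau_t$ extend to a family of effective cycles $Z_t$ over an irreducible base. The pairs $(t,x)$ with $Z_{t*}[x]=[x]$ form a countable union of Zariski closed subsets of the total space. It contains the very general fibres, so it is everything. By Lemma \ref{limit}, the cycle obtained on $X\times X$ acts on $CH_0(X)$ as $\tau$.
\end{proof}

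\begin{corollary}
\label{cor}
Let $\tau$ be a symplectomorphism of a projective variety $X$ of $K3^{[n]}$-type.
\begin{itemize}
\item[(i)] If $n=2$, or if $\tau$ is regular and of finite order, then $\tau$ is the identity on $CH_0(X)$.
\item[(ii)] In all cases $\tau^2$ is the identity on $CH_0(X)$.
\end{itemize}
Moreover, the group of all birational automorphisms of $X$ acts on $CH_0(X)$ through a finite abelian quotient.
\end{corollary}

\begin{proof}
The action on $H^\vee/H$ is $\pm1$. It is trivial for $n=2$, and for regular symplectomorphisms of finite order by \cite{Mon}. This gives (i) and (ii). By Theorem \ref{main}, the action of a birational automorphism on $CH_0(X)$ depends only on this sign and on its eigenvalue on $\sigma$. That eigenvalue is a root of unity of bounded order.
\end{proof}

\end{document}
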